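# Lyapunov exponents of multi-frequency analytic cocycles: the exponent 2/(d+1) and the failure of Hölder continuity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study analytic, possibly singular, matrix cocycles over a Diophantine translation of $\mathbb T^d$. For almost every frequency, near any cocycle with a gap in its Lyapunov spectrum, we prove large deviation bounds $\exp(-\varepsilon n^b)$ and the modulus of continuity $\exp(-(\log 1/h)^b)$ for every $b<2/(d+1)$. For $d\ge2$ we show that no $b>3/(d+1)$ is possible and that Hölder continuity fails. The main tool is a sharp bound for the number of visits of an orbit to a thin semialgebraic set.

## 1. Introduction

Fix $d,m\ge1$ and $r>0$. We write $|\cdot|$ for the maximum norm of a vector and for the Lebesgue measure of a set, and $\|\cdot\|$ for Euclidean and operator norms. Let $\mathcal C$ be the space of bounded holomorphic $\mathbb Z^d$-periodic maps
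$$A:\{z\in\mathbb C^d:|\operatorname{Im}z|<r\}\to \mathrm{Mat}_m(\mathbb C),$$
with the supremum norm $\|\cdot\|_r$. No invertibility is assumed.

We write $\omega\in \mathrm{DC}(\tau)$ if $\operatorname{dist}(\ell\cdot\omega,\mathbb Z)\ge c|\ell|^{-\tau}$ for some $c>0$ and all $\ell\in\mathbb Z^d\setminus\{0\}$. Necessarily $\tau\ge d$. Call $\omega$ *typical* if this holds for every $\tau>d$. Almost every $\omega$ is typical.

Put $Tx=x+\omega$ and $A_n(x)=A(T^{n-1}x)\cdots A(x)$. Let $L_1\ge\dots\ge L_m$ be the Lyapunov exponents, set $L_{m+1}=-\infty$, and let $\Lambda_k=L_1+\dots+L_k$. If $L_k(A)>L_{k+1}(A)$, let $\Pi_k(A,x)$ be the projection onto the fast $k$-dimensional Oseledets space $E^+(x)$ along the slow space $E^-(x)$. Finally, put
$$w_b(h)=\exp\big(-(\log 1/h)^b\big).$$

### Previous results

For cocycles with $\det A\not\equiv0$, Duarte and Klein [DK1] proved a locally uniform large deviation estimate, with deviation $Cn^{-a}$ and measure $e^{-n^b}$. Near a gap they deduced a modulus of continuity $w_b$ for $\Lambda_k$ and for the Oseledets data. The exponents $a,b>0$ are small and unspecified. For $d=1$ and strongly Diophantine $\omega$ they obtained the nearly Hölder modulus $\exp(-c\log(1/h)/(\log\log 1/h)^p)$.

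In [DK3] they extended the weak-Hölder theorem to identically singular cocycles, again with unspecified exponents. Powell [P] obtained pointwise moduli for $2\times2$ cocycles. For $d=1$, Hölder continuity is known in special classes, such as Schrödinger [GS] and Jacobi [T] cocycles.

For $d\ge2$, the best explicit exponents I know of concern the integrated density of states of Schrödinger operators with positive Lyapunov exponent:

- $b=1/3$ for $d=2$, by Goldstein and Schlag [GS] (see [Li, §3.1]);
- any $b<1/(d^3\tau^2)$ for $\omega\in\mathrm{DC}(\tau)$, and any $b<1/d^3$ for almost every $\omega$, by Liu [Li, §3.1].

### New results

**Theorem 1.** Let $\omega\in\mathrm{DC}(\tau)$, $A\in\mathcal C$ and $L_k(A)>L_{k+1}(A)$. There are $c>0$ and a neighbourhood $\mathcal U$ of $A$, on which the gap persists, with the following property. For all
$$0<a<\frac1{\tau+1},\qquad 0<b<\frac2{\tau+1}$$
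there are $n_*$ and $h_*>0$ such that:

(i) For $B\in\mathcal U$, $n\ge n_*$ and $\varepsilon\ge n^{-a}$,
$$\Big|\Big\{x\in\mathbb T^d:\Big|\tfrac1n\log\|\wedge^kB_n(x)\|-\Lambda_k(B)\Big|>\varepsilon\Big\}\Big|\le e^{-\varepsilon n^b}.$$

(ii) For $B,B'\in\mathcal U$ with $\|B-B'\|_r\le h\le h_*$,
$$|\Lambda_k(B)-\Lambda_k(B')|\le w_b(h),\qquad \big|\{x:\|\Pi_k(B,x)-\Pi_k(B',x)\|>h^c\}\big|\le w_b(h).$$

(iii) If $d=1$, then (ii) holds with $h^c$ in place of $w_b(h)$.

The components of the Oseledets filtration and decomposition attached to a gap pattern are the ranges of the projections $\Pi_k$, $I-\Pi_k$ and $\Pi_{k'}-\Pi_k$. So they have the same modulus in the integrated distances of [DK1].

**Corollary.** Let $\omega\in\mathrm{DC}(\tau)$ and let $V$ be real analytic on $\mathbb T^d$. On any compact energy interval where the Lyapunov exponent is positive, the integrated density of states of $\Delta+V(x+n\omega)$ on $\ell^2(\mathbb Z)$ has modulus of continuity $O(w_b)$ for every $b<2/(\tau+1)$.

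For almost every $\omega$, this replaces $1/d^3$ by $2/(d+1)$, and $1/3$ by $2/3$ when $d=2$. Without a gap we obtain half of this exponent.

**Theorem 2.** Let $\omega\in\mathrm{DC}(\tau)$ and $\det A\not\equiv0$. There are $C,c>0$ such that for all $B$ near $A$, all $n\ge1$ and all $\varepsilon>0$,
$$\Big|\Big\{x:\Big|\log\|B_n(x)\|-\int\log\|B_n\|\Big|>\varepsilon n\Big\}\Big|\le C\exp\big(-c\varepsilon n^{1/(\tau+1)}\big).$$

The next theorem shows that the decay of $b$ with $d$ is real.

**Theorem 3.** Let $d\ge2$ and $\omega\in\mathrm{DC}(\tau)$. There is an entire periodic function $g$, nonnegative on $\mathbb T^d$, such that the cocycles
$$A^h=\begin{pmatrix}g&h\\ h&1\end{pmatrix}$$
satisfy $L_1(A^0)=1$ and $L_2(A^0)=0$, and for infinitely many $n$, with $h=e^{-n}$,
$$\big|\{x:\log\|A^0_n(x)\|=0\}\big|\ge e^{-\psi(n)},\qquad L_1(A^h)-L_1(A^0)\ge e^{-\psi(n)}.$$
Here $\psi(n)=n^{1-c/\log\log n}$. If $d\ge3$ and $\omega$ is typical, one can take $\psi(n)=n^{3/(d+1)+o(1)}$.

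Thus, for every $d\ge 2$, exponential large deviations, Hölder continuity and even the nearly Hölder modulus all fail in the class studied in [DK1]. For typical $\omega$ and $d\ge2$, the supremum $b^*$ of the exponents for which Theorem 1(ii) holds for all cocycles with a gap satisfies
$$\frac2{d+1}\le b^*\le\frac3{d+1}.$$
I do not determine $b^*$ exactly. The examples have singular points, so they do not decide Hölder continuity for invertible or Schrödinger cocycles.

Theorem 1 rests on a counting result. A set has *complexity at most $D$* if it is a Boolean combination of sets $\{P_i=0\}$ and $\{P_i<0\}$, where the $P_i$ are real polynomials with $\sum\deg P_i\le D$.

**Theorem 4.** Let $\omega\in\mathrm{DC}(\tau)$ and $\theta>0$. There is $C$ such that for all $N,D\ge1$, all $x\in\mathbb T^d$, and all $S\subset[0,1]^d$ of complexity at most $D$ with $|S|\le N^{-C}$,
$$\#\{0\le j<N:x+j\omega\in S+\mathbb Z^d\}\le CD^CN^{\frac{\tau-1}{\tau+1}+\theta}.$$

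For almost every $\omega$, Liu, Powell, Tang, Wang, Zhang and Zhou [L+] proved such a bound with exponent $(d-1)/d+\theta$. They also found hyperplanes with $N^{(d-1)/(d+1)-\theta}$ visits. Theorem 4 closes this gap: the optimal exponent is $(d-1)/(d+1)$.

Throughout, $\alpha=1/(\tau+1)$, and $Q(x,\rho)$ is the real cube of centre $x$ and radius $\rho$. The constants $C,c>0$ may change from line to line.

## 2. Tools

The three lemmas below are variants of standard facts.

**Lemma 1 (equidistribution).** There is $C_0$ such that, if $0<\rho\le1/4$ and $J\ge C_0\rho^{-\tau}$, then any $J$ consecutive points of an orbit visit any cube of radius $\rho$ between $cJ\rho^d$ and $CJ\rho^d$ times.

*Proof.* We must count the points in $X=[0,1)\times[-1,1]^d$ of a translate of the lattice
$$\{(j/J,(j\omega-w)/\rho):(j,w)\in\mathbb Z^{1+d}\}.$$
Choose a Schwartz function $\Psi_+\ge1_X$ with compactly supported Fourier transform. Let $v_0$ be the centre of $X$ and put
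$$\Psi_-(v)=c\,(1-16\|v-v_0\|^2)\,\Psi_+(\lambda(v-v_0)).$$
For large $\lambda$ and small $c$ we have $\int\Psi_->0$ and $\Psi_-\le1_X$. Also $\widehat\Psi_-$ has compact support.

The dual lattice consists of the vectors $(J(\ell_0+\ell\cdot\omega),-\rho\ell)$ with $(\ell_0,\ell)\in\mathbb Z^{1+d}$. If $C_0$ is large, the Diophantine condition puts all nonzero ones outside the supports of $\widehat\Psi_\pm$. By Poisson summation, the sum of $\Psi_\pm$ over the translated lattice is $J\rho^d\int\Psi_\pm$. ∎

**Lemma 2 (Cartan estimate).** Let $F$ be a holomorphic matrix function, $U=\log\|F\|$ and $H>0$.

(a) Suppose $x_0\in\mathbb R^d$, $U\le\Lambda$ on $\{z\in\mathbb C^d:|z-x_0|<6\rho\}$, and $U(x_0)\ge\Lambda-H$. Then for $t>0$,
$$|\{x\in Q(x_0,\rho):U(x)<\Lambda-t\}|\le C_d\,\rho^de^{-t/H}.$$

(b) Suppose $F$ is periodic, $U\le H$ on $\{|\operatorname{Im}z|<r\}$, and $\max_{\mathbb T^d}U\ge-H$. Then $\|U\|_{L^2(\mathbb T^d)}\le C_{d,r}H$.

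*Proof.* We use Cartan's theorem [Le, Lecture 11]. It states that if $f$ is holomorphic on $|\zeta|\le2e\rho$ and $\log|f|\le\log|f(0)|+H$ there, then for $0<\eta<1$,
$$\log|f|\ge\log|f(0)|-H\log(C/\eta)$$
on $|\zeta|\le\rho$, outside discs whose radii sum to at most $\eta\rho$.

For (a), choose unit vectors $u,v$ with $|\langle F(x_0)u,v\rangle|=\|F(x_0)\|$. Apply Cartan's theorem to $\zeta\mapsto\langle F(x_0+\zeta y)u,v\rangle$ for each real $y$ with $|y|=1$, and integrate in polar coordinates.

For (b), take $\rho=\min(r,1)/7$. If $U(x_0)\ge H-H'$, then by (a) every cube of radius $\rho/4$ inside $Q(x_0,\rho)$ contains a point where $U\ge H-CH'$. After boundedly many repetitions, every cube of radius $\rho/4$ contains a point where $U\ge-CH$. Apply (a) once more and integrate in $t$. ∎

The next lemma is a form of the avalanche principle of [GS]. Here $s_2$ denotes the second singular value.

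**Lemma 3.** Let $g_1,\dots,g_q$ be nonzero matrices, $0<\chi\le1$ and $q\kappa\le\chi^2/100$. Suppose that
$$s_2(g_i)\le\kappa\|g_i\|,\qquad \|g_{i+1}g_i\|\ge\chi\|g_{i+1}\|\|g_i\|,\qquad\|g_i'-g_i\|\le\kappa\|g_i\|.$$
Then
$$\log\|g_q'\cdots g_1'\|=\sum_{i=1}^q\log\|g_i\|+\sum_{i=1}^{q-1}\log\frac{\|g_{i+1}g_i\|}{\|g_{i+1}\|\|g_i\|}+O(q\kappa/\chi^2).$$

*Proof.* Normalise $\|g_i\|=1$. Let $p_i$ be the leading rank-one term in a singular value decomposition of $g_i$. Then $g_i'=p_i+e_i$ with $\|e_i\|\le2\kappa$.

The numbers $t_i=\|p_{i+1}p_i\|$ are within $2\kappa$ of $\|g_{i+1}g_i\|$, so $\chi/2\le t_i\le1$. Since the $p_i$ have rank one, $\|p_j\cdots p_i\|=t_i\cdots t_{j-1}$.

Expand the product of the $p_i+e_i$. A term with $s$ factors $e_i$ loses at most $2s$ of the factors $t_i$, so its norm is at most $(8\kappa/\chi^2)^s\prod t_i$. Hence
$$\|g_q'\cdots g_1'-p_q\cdots p_1\|\le\big((1+8\kappa/\chi^2)^q-1\big)\prod t_i .$$
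Taking logarithms gives the claim. ∎

We also use the Yomdin–Gromov lemma with polynomial dependence on the complexity [BN, Theorem 1].

**Parametrisation theorem.** A set $X\subset[0,1]^n$ of complexity at most $D$ and dimension at most $\mu$ is covered by the images of at most $C_{n,s}D^{C_n}$ maps $(0,1)^\mu\to X$ whose derivatives up to order $s$ are bounded by $C_s$.

Taking $s=1$, such a set is covered by $CD^C\sigma^{-\mu}$ cubes of radius $\sigma$, for any $\sigma\le1$.

## 3. Proof of Theorem 4

We regard visits as integer points near a cylinder with direction $\xi=(1,\omega)$. Step 1 is the method of Bombieri–Pila and Pila–Wilkie [BP, PW], in an approximate form as in Habegger [H]. Step 2 uses the Diophantine condition to gain one dimension.

We may assume that $x,\omega\in[0,1]^d$ and that $N$ is large. Choose an integer $q$ so large that, with $s=\lceil3q/\theta\rceil$,
$$R:=\binom{q+d+1}{d+1}>2s^d .$$
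Put $\delta=N^{-2q(\tau+1)-1}$ and assume $|S|\le\delta^{2d}$. Implied constants depend only on $\omega,\tau,\theta$.

Let $Z$ be the zero set in $[0,1]^d$ of the product of the nonconstant polynomials defining $S$. It contains $\partial S$, has complexity $O(D)$, and has dimension at most $d-1$. By the measure bound, every point of $S$ is within $\delta^2$ of $Z$.

Define $\pi:\mathbb R^{1+d}\to\mathbb R^d$ by $\pi(t,w)=x+t\omega-w$. This map is constant along $\xi$. Each visit $j$ gives an integer point $p=(j,w)$ with $|p|=O(N)$ and $\pi(p)\in S$. We call these the *visit points*.

**Step 1: the visit points lie on few hypersurfaces of bounded degree.** Cover $Z$ by $O(D^C)$ maps $\phi$ on $(0,1)^{d-1}$ with bounded $C^s$ norm. For each of them put
$$\Phi(t,v)=(Nt,\;x+Nt\omega-\phi(v)),\qquad (t,v)\in[0,1]\times(0,1)^{d-1}.$$
Each $\Phi$ has $C^s$ norm $O(N)$, and every visit point is within $\delta^2$ of the image of some $\Phi$. Divide each parameter domain into $O(N^{d\theta})$ cubes of side at most $N^{-\theta}$, and fix one cube.

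There are more than $N^{qR}$ polynomials $P$ in $d+1$ variables of degree at most $q$ with coefficients in $\{0,\dots,N^q\}$. At the centre of the cube, $P\circ\Phi$ has at most $s^d$ Taylor coefficients of order less than $s$, each of size $O(N^{2q})$. These coefficient vectors lie in $O(N^{2qs^d})$ boxes of side $1/(4s^d)$. Since $R>2s^d$, two of them lie in the same box.

Subtracting, we get a nonzero integer polynomial $P$ with coefficients bounded by $N^q$. By Taylor's formula, on the cube,
$$|P\circ\Phi|\le\tfrac14+O(N^{2q-\theta s})\le\tfrac12 .$$
At an integer point $p$ within $\delta^2$ of the image of the cube, $|P(p)|\le\frac12+O(N^{2q}\delta^2)<1$. Hence $P(p)=0$.

Let $\mathcal P$ consist of all these polynomials and their nonzero partial derivatives of all orders. Then $\#\mathcal P=O(D^CN^{d\theta})$. For every visit point $p$ there is $P\in\mathcal P$ with
$$P(p)=0,\qquad\nabla P(p)\ne0.$$
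Indeed, take a suitable derivative whose order is one less than the order of vanishing at $p$.

**Step 2: transversality.** The vector $\nabla P(p)$ is a nonzero *integer* vector of size $O(N^{2q})$. The Diophantine condition therefore gives
$$|\partial_\xi P(p)|\ge cN^{-2q\tau}.$$
The first and second derivatives of $P$ are $O(N^{2q})$ near $p$. So the same bound holds, with $c/2$, within distance $2\delta$ of $p$.

Choose $p'$ with $|p'-p|\le\delta^2$ and $\pi(p')\in Z$. Then
$$|P(p')|=O(N^{2q}\delta^2)=O(N^{-2q\tau-1}\delta).$$
Hence $P$ has a zero on the segment $p'+[-\delta,\delta]\xi$, and $\partial_\xi P\neq0$ at that zero. The map $\pi$ is constant on the segment.

Put $\tilde P(t,y)=P(Nt,x+Nt\omega-y)$. We have shown that $(j/N,\pi(p))$ is within $2\delta$ of
$$Y_P=\{(t,y)\in[-1,1]\times Z:\ \tilde P(t,y)=0,\ \partial_t\tilde P(t,y)\ne0\}.$$
This set has complexity $O(D)$. Its projection to $Z$ has finite fibres, so $\dim Y_P\le d-1$.

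**Step 3: counting.** Let $\sigma=N^{-\alpha}$. The $2\delta$-neighbourhood of $Y_P$ is covered by $O(D^C\sigma^{1-d})$ cubes of radius $\sigma$.

If $(j/N,\pi(p))$ lies in a given one of these cubes, then $j$ lies in a fixed interval of length $2N\sigma=2\sigma^{-\tau}$, and $x+j\omega$ lies in a fixed cube of radius $\sigma$ in $\mathbb T^d$. By Lemma 1 there are $O(\sigma^{d-\tau})$ such $j$.

Summing over the cubes and over $\mathcal P$ gives
$$O(D^CN^{d\theta}\sigma^{1-\tau})=O\big(D^CN^{\frac{\tau-1}{\tau+1}+d\theta}\big).$$
Replacing $\theta$ by $\theta/d$ completes the proof. ∎

## 4. A first large deviation estimate

For a cocycle $B$ write
$$U_n=\log\|B_n\|,\qquad M_n=\int_{\mathbb T^d}U_n,\qquad \delta_n=M_{n+1}-M_n .$$

**Lemma 4.** Let $K\ge1$ and $n\geq 1$. Suppose that $\|B\|_r\le e^K$, $M_n\ge-Kn$ and $\delta_n\ge-K$. Then
$$|\{|U_n-M_n|>t\}|\le C\exp(-ct\,n^{\alpha-1})\qquad(t>0),$$
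where $C,c$ depend only on $K,r,\omega,\tau$.

*Proof.* Both $K+U_n-U_{n+1}$ and $K+U_n\circ T-U_{n+1}$ are nonnegative and have integral $K-\delta_n$. Hence $G=|U_n\circ T-U_n|$ satisfies $\int G\le4K$.

Let $U^*=U_n(x_*)$ be the maximum of $U_n$ on $\mathbb T^d$. Then $U^*\ge-Kn$, and the three lines theorem gives
$$U_n(z)\le U^*+2Kn|\operatorname{Im}z|/r.\tag{1}$$
Put $\rho=n^{-\alpha}\min(r,1)/20$, $H=n^{1-\alpha}$ and $J=\lceil C_0\rho^{-\tau}\rceil$. Both $n\rho$ and $J$ are $O(H)$.

By (1) and Lemma 2(a), the mean of $U^*-U_n$ over $Q=Q(x_*,\rho)$ is $O(H)$. By Lemma 1,
$$\int_Q\sum_{0\le j<J}G(T^jx)\,dx\le CJ\rho^d\int G\le CH|Q|.$$
So there is $x_0\in Q$ with $U_n(T^jx_0)\ge U^*-CH$ for all $0\le j<J$.

Cover the torus by $O(\rho^{-d})$ cubes of radius $\rho$. By Lemma 1, each contains one of the points $T^jx_0$. Apply Lemma 2(a) at that point with radius $2\rho$, using (1), and sum. This gives
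$$|\{U_n<U^*-t\}|\le Ce^{-ct/H}.$$
Integrating in $t$ shows $0\le U^*-M_n\le CH$, and the lemma follows. ∎

**Proof of Theorem 2.** Suppose $\|B\|_r\le e^K$ near $A$. The least singular value of $B(x)$ is at least $|\det B(x)|e^{-(m-1)K}$. Hence, for all $n\ge0$,
$$\delta_n\ge\int\log|\det B|-(m-1)K .$$
By Lemma 2(b), the right side is bounded below uniformly for $B$ near $A$. Since $M_0=0$, Lemma 4 applies for all $n$ after enlarging $K$. ∎

## 5. Uniform estimates near a gap

We begin the proof of Theorem 1. The map $B\mapsto\wedge^kB$ is locally Lipschitz. Passing to exterior powers and multiplying by a constant, we may assume
$$k=1,\qquad L_1(A)=0,\qquad L_2(A)<-41\gamma\quad\text{for some }\gamma\in(0,1).$$
We return to the original $\Pi_k$ in Section 7. Fix $K\ge1$ with $\|B\|_r\le e^K$ near $A$, and put $K_1=2K+41$. From now on, all constants and all thresholds implicit in the word "large" are uniform in $B$.

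For $B$ near $A$, large $n$ and all $x\in\mathbb T^d$,
$$\|B_n(x)\|\le e^{\gamma n},\qquad\|\wedge^2B_n(x)\|\le e^{-40\gamma n}.\tag{2}$$
To see this, choose $l$ and $\eta>0$ such that the continuous function $\varphi=\log(\|A_l\|+\eta)$ has integral less than $\gamma l/2$. For $B$ near $A$,
$$U_n(x)\le Kl+\sum_{0\le i<\lfloor n/l\rfloor}\varphi(T^{il}x).$$
Unique ergodicity of $T^l$ gives the first bound. The same argument applied to $\wedge^2A$ gives the second.

For an integer interval $I=[i,i+p)$ put $U_I(z)=U_p(z+i\omega)$. Let
$$\mathcal B_p=\{x\in\mathbb T^d:U_p(x)<-\gamma p\}.$$
Call $I$ *good at $x$* if $T^ix\notin\mathcal B_p$. In that case (2) gives $s_2(B_p(T^ix))\le e^{-39\gamma p}$ for large $p$.

An *$n$-chain at $x$* is a sequence of $q\le e^{\gamma n}$ consecutive intervals $I_1,\dots,I_q$, with lengths in $[n,2n]$, such that all $I_i$ and all $I_i\cup I_{i+1}$ are good at $x$. For such a chain and large $n$, (2) gives
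$$\sigma_i(x):=U_{I_i}(x)+U_{I_{i+1}}(x)-U_{I_i\cup I_{i+1}}(x)\in[0,8\gamma n].$$
If $z\in\mathbb C^d$ and $|z-x|\le6e^{-K_1n}$, Cauchy's estimate shows that the block matrices at $z$ and at $x$ differ by at most $e^{-40n}$. So Lemma 3 applies with $\kappa=e^{-38\gamma n}$ and $\chi=e^{-8\gamma n}$. For $I=\bigcup I_i$ it gives
$$U_I(z)=\sum_iU_{I_i}(x)-\sum_i\sigma_i(x)+O(e^{-\gamma n}),\qquad |z-x|\le6e^{-K_1n}.\tag{3}$$

Put $\mu_l=\max_{l\le p\le4l}|\mathcal B_p|$ and $\eta_l=e^{-\gamma l}+l\mu_l^{1/2}$.

**Lemma 5.** If $l$ is large and $\mu_l<1/5$, then the numbers $\delta_n$ with $2l\le n\le5l$ are finite and differ from one another by $O(\eta_l)$.

*Proof.* Let $p_1,p_2,p_3\in[l,2l]$. Outside a set of measure at most $5\mu_l<1$, three consecutive intervals of these lengths form an $l$-chain. There (3) gives
$$U_{p_1+p_2+p_3}=U_{p_1+p_2}+U_{p_2+p_3}\circ T^{p_1}-U_{p_2}\circ T^{p_1}+O(e^{-\gamma l}).$$
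Each of the four functions is therefore at least $-Cl$ somewhere. By Lemma 2(b), each has $L^2$ norm $O(l)$. Integrate, using Cauchy–Schwarz on the exceptional set:
$$M_{p_1+p_2+p_3}=M_{p_1+p_2}+M_{p_2+p_3}-M_{p_2}+O(\eta_l).$$
Subtracting these relations for $p_1+1$ and $p_1$ gives
$$\delta_{n+p}=\delta_n+O(\eta_l)\qquad(2l\le n<4l,\ \ l\le p\le2l).$$
This links each index in $[2l,3l]$ to $4l$, each index in $[3l,4l]$ to $2l$, and each index in $[4l,5l]$ to $3l$. ∎

**Proposition 6.** There is a neighbourhood $\mathcal U$ of $A$ on which $|L_1(B)|\le\gamma/2$ and $L_2(B)\le-39\gamma$, and on which, for large $n$ and all $t>0$,
$$|\{|U_n-nL_1(B)|>t\}|\le C\exp(-ct\,n^{\alpha-1}),\tag{4}$$
$$|\delta_n-L_1(B)|\le C\sum_{l\ge\lfloor n/2\rfloor}\eta_l.\tag{5}$$

*Proof.* First consider $A$ itself. By subadditivity, $M_n(A)\ge0$.

By analyticity, $A_n(x)$ has its maximal rank for almost every $x$. These ranks are positive and nonincreasing in $n$. Choose $p$ such that $A_p$ and $A_{p+1}$ have the same maximal rank $s$.

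For $n\ge p$ and $y=T^{n-p}x$, the range of $A_n(x)$ lies in the range of $A_p(y)$. For almost every $y$, the restriction of $A(T^py)$ to the latter range has least singular value at least
$$e^{-(s-1)K}\,\frac{\|\wedge^sA_{p+1}(y)\|}{\|\wedge^sA_p(y)\|}.$$
The logarithm of this expression is integrable by Lemma 2(b). Hence $\delta_n(A)\ge-C$.

Lemma 4 now gives $|\mathcal B_n(A)|\le Ce^{-cn^\alpha}$. By Lemma 5, $\delta_n(A)$ converges. Its limit is $\lim M_n(A)/n=0$.

Now take $l_0$ large, so that in particular $|\delta_n(A)|<\gamma/8$ for $n\ge l_0$. Each map $B\mapsto M_n(B)$ is continuous at $A$, by almost everywhere convergence and the $L^2$ bound of Lemma 2(b). Choose $\mathcal U$ so that
$$M_{l_0}(B)\ge-\gamma l_0/2,\qquad|\delta_n(B)|<\gamma/4\quad(l_0\le n\le4l_0).$$

Suppose that $l\ge l_0$ and $|\delta_n(B)|\le\gamma/2$ for $l_0\le n\le4l$. For these $n$ we have $M_n\ge-\gamma n/2$. So Lemma 4 gives $|\mathcal B_n|\le Ce^{-cn^\alpha}$, with constants independent of $l_0$. By Lemma 5,
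$$|\delta_n-\delta_{4l}|\le Ce^{-cl^\alpha}\qquad(4l\le n\le4l+4).$$
For large $l_0$, the sum of these errors over $l\ge l_0$ is less than $\gamma/4$. By induction on $l$, we get $|\delta_n(B)|\le\gamma/2$ and $|\mathcal B_n|\le Ce^{-cn^\alpha}$ for all $n\ge l_0$.

By Lemma 5 again, $\delta_n(B)$ converges, necessarily to $L_1(B)$, and (5) holds. The errors in (5) are summable in $n$, so $M_n=nL_1(B)+O(1)$. Lemma 4 then gives (4). The bound on $L_2(B)$ follows from (2). ∎

## 6. Proof of Theorem 1(i)

We combine Theorem 4 with Cartan's estimate on very small polydiscs. The use of two auxiliary scales follows Bourgain, Goldstein and Schlag [BGS].

Fix $\theta>0$ with $2\alpha-3\theta>\max(a,b)$. Let $B\in\mathcal U$ and $L=L_1(B)$. For large $N$ put
$$n=\lceil(\log N)^{2/\alpha}\rceil,\qquad n'=\lceil n^{2/\alpha}\rceil,\qquad\rho=e^{-K_1n}.$$
Both $n$ and $n'$ are $N^{o(1)}$, and $N\le e^{\gamma n}$.

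**Step 1: every orbit has few resonances.** Let $\mathcal R=\bigcup_{n\le p\le4n}\mathcal B_p$. We claim that for every $x$,
$$\#\{0\le j<N:T^jx\in\mathcal R\}\le\nu:=N^{1-2\alpha+2\theta}.\tag{6}$$

Divide $[0,1]^d$ into $O(1)$ cubes $Q$ of radius at most $r/4$. For $n\le p\le4n$, a Taylor polynomial $\tilde B_p$ of degree $O(n)$ approximates $B_p$ on $Q$ within $e^{-\gamma p}$. With $m$ the size of the matrices and $\|\cdot\|_{HS}$ the Hilbert–Schmidt norm, set
$$S=\{y\in Q:\|\tilde B_p(y)\|_{HS}^2<4me^{-2\gamma p}\}.$$
This set contains $\mathcal B_p\cap Q$ and has complexity $O(n)$. On it, $U_p\le-\gamma p+C$. Since $|L|\le\gamma/2$, (4) gives
$$|S|\le Ce^{-cn^\alpha}\le Ce^{-c(\log N)^2}.$$
So Theorem 4 applies. Since $(\tau-1)/(\tau+1)=1-2\alpha$, summing over $p$ and $Q$ proves (6).

**Step 2: a dense set of reference points.** Partition $[0,N)$ into *long intervals*, with lengths in $[n',2n']$. Let $\mathcal G$ be the set of $x$ at which these form an $n'$-chain and
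$$|U_N(x)-NL|\le n^2N^{1-\alpha}.$$
By (4), the complement of $\mathcal G$ has measure at most $CNe^{-cn^2}<\rho^d$. Hence $\mathcal G$ meets every cube of radius $\rho/2$.

**Step 3: an upper bound near each reference point.** Fix $x\in\mathcal G$, and let $z\in\mathbb C^d$ satisfy $|z-x|<6\rho$.

Call a long interval *resonant* if it contains some $j$ with $T^jx\in\mathcal R$. Split $[0,N)$ into *pieces*: the individual resonant long intervals, and the maximal runs of nonresonant ones. By (6) there are at most $2\nu+1$ pieces.

Apply (3) at the point $x$ and scale $n'$, both to $[0,N)$ and to each piece $I$. Up to the error terms, the two expressions differ only by the terms $\sigma_i$ at the junctions between pieces. Therefore
$$U_N(x)\ge\sum_IU_I(x)-C\nu n'.$$

For a resonant piece, $U_I(z)\le2Kn'$ and $U_I(x)\ge-2\gamma n'$.

A nonresonant piece can be cut into intervals with lengths in $[n,2n]$. By the definition of $\mathcal R$, these form an $n$-chain at $x$. Applying (3) at scale $n$, at both $z$ and $x$, gives $|U_I(z)-U_I(x)|\le1$.

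By submultiplicativity,
$$U_N(z)\le\sum_IU_I(z)\le U_N(x)+C\nu n'\le U_N(x)+H,\qquad H:=N^{1-2\alpha+3\theta}.$$

**Step 4: conclusion.** By Step 3 and Lemma 2(a), for $x\in\mathcal G$ and $t>0$,
$$|\{y\in Q(x,\rho):|U_N(y)-U_N(x)|>t\}|\le C\rho^de^{-t/H}.$$
By Step 2, $O(\rho^{-d})$ such cubes cover the torus. Thus
$$|\{|U_N-NL|>n^2N^{1-\alpha}+t\}|\le Ce^{-t/H}.$$
Let $\varepsilon\ge N^{-a}$ and take $t=\varepsilon N/2$. Since $a<\alpha$, we have $n^2N^{1-\alpha}\le t$ for large $N$. By the choice of $\theta$, for large $N$,
$$|\{|U_N-NL|>\varepsilon N\}|\le C\exp\big(-\tfrac12\varepsilon N^{2\alpha-3\theta}\big)\le e^{-\varepsilon N^b}.\qquad∎$$

## 7. Proof of Theorem 1(ii), (iii) and the Corollary

Suppose that for some $0<\beta\le1$, uniformly on $\mathcal U$,
$$|\mathcal B_n|\le Ce^{-cn^\beta}.\tag{7}$$
We show that (ii) then holds with $C\exp(-c(\log1/h)^\beta)$ in place of $w_b(h)$. Part (i) with $\varepsilon=\gamma/2$ gives (7) for every $\beta<2\alpha$, so taking $b<\beta<2\alpha$ proves (ii). For (iii) we will verify (7) with $\beta=1$.

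Let $\|B-B'\|_r\le h$ and $n=\lfloor K_1^{-1}\log(1/h)\rfloor$. For small $h$, telescoping gives
$$\|B_p-B_p'\|_r\le pe^{Kp}h\le e^{-40n}\qquad(p\le2n).\tag{8}$$

**Lyapunov exponents.** Let $p\in\{n,n+1\}$. Outside $\mathcal B_p(B)$, (8) shows that $\log\|B_p\|$ and $\log\|B_p'\|$ differ by at most $e^{-n}$. Both functions have $L^2$ norm $O(n)$. By (7) and Cauchy–Schwarz,
$$|\delta_n(B)-\delta_n(B')|\le Ce^{-cn^\beta}.$$
By (5) and (7), $|\delta_n-L_1|\le Ce^{-cn^\beta}$ for both cocycles. Hence $|L_1(B)-L_1(B')|\le Ce^{-cn^\beta}$, as required.

**Oseledets projections.** Let $v_n(x)$ be the top right singular direction of $B_n(x)$, and let $u_n(x)$ be the top left singular direction of $B_n(T^{-n}x)$. By the multiplicative ergodic theorem (see [DK2, Chapter 4]), they converge almost everywhere to $v=(E^-)^\perp$ and $u=E^+$. We represent directions by unit vectors and measure their distance by the sine of the angle.

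By (7), outside a set of measure $Ce^{-cn^\beta}$, all the intervals
$$[0,2^in),\quad[-2^in,0)\quad(i\ge0),\qquad[-n,n)$$
are good for both $B$ and $B'$. Fix such an $x$.

For a matrix $g$ and a vector $y$, the component of $g^*y$ orthogonal to the top right singular direction of $g$ has norm at most $s_2(g)\|y\|$. Applied with $g=B_p(x)$ and $p=2^in$, this gives
$$\operatorname{dist}(v_{2p},v_p)\le\frac{s_2(B_p(x))\,\|B_p(T^px)\|}{\|B_{2p}(x)\|}\le e^{-36\gamma p}.$$
With primes referring to $B'$, it also gives
$$\operatorname{dist}(v_n,v_n')\le\frac{s_2(B_n(x))+\|B_n(x)-B_n'(x)\|}{\|B_n'(x)\|}\le2e^{-38\gamma n}.$$
The same bounds hold for $u$, by taking adjoints. Summing over $i$, we find that $v,v'$ are within $Ce^{-36\gamma n}$ of $v_n$, and that $u,u'$ are within $Ce^{-36\gamma n}$ of $u_n$.

Approximate both factors of $B_n(x)B_n(T^{-n}x)$ by rank-one matrices, as in Lemma 3. Since $[-n,n)$ is good, we obtain
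$$|\langle v_n,u_n\rangle|\ge e^{-4\gamma n}-2e^{-38\gamma n}.$$
Hence $|\langle v,u\rangle|$ and $|\langle v',u'\rangle|$ are at least $e^{-5\gamma n}$.

Now undo the passage to exterior powers. The vectors $v$ and $u$ are the Plücker vectors of $(E^-)^\perp$ and $E^+$ for the original cocycle. If $V$ and $W$ are orthonormal frames of these spaces, then
$$\Pi_k=W(V^*W)^{-1}V^*,\qquad\|(V^*W)^{-1}\|\le|\det V^*W|^{-1}=|\langle v,u\rangle|^{-1}\le e^{5\gamma n}.$$
The frames for $B'$ can be chosen within $Ce^{-36\gamma n}$ of $V$ and $W$. Therefore
$$\|\Pi_k(B,x)-\Pi_k(B',x)\|\le Ce^{-26\gamma n}\le h^c.$$
This proves (ii).

**The case $d=1$.** We prove (7) with $\beta=1$. Put $J=\lfloor\gamma n/(8K)\rfloor$ and $N=n+J$. Let $U^*=U_N(x_*)=\max_{\mathbb T}U_N$, so that $U^*\ge NL_1(B)\ge-\gamma N/2$. If $x\in\mathcal B_n$, submultiplicativity gives
$$U_N(x-j\omega)\le-\gamma n+KJ\le U^*-\gamma n/4\qquad(0\le j\le J).\tag{9}$$

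Let $\rho=N^{-\alpha}$. Choose a matrix coefficient $f$ of $B_N$, taken between unit vectors, with $\log|f(x_*)|=U^*$. By (1), $\log|f|\le U^*+CN\rho$ on $|z-x_*|<6\rho$. By Jensen's formula, $f$ has $O(N\rho)$ zeros $\zeta_i$ in $|z-x_*|<2\rho$. Dividing by their Blaschke product and applying Harnack's inequality gives
$$U_N(y)\ge\log|f(y)|\ge U^*-CN\rho+\sum_i\log|y-\zeta_i|\qquad(|y-x_*|\le\rho).$$

By Lemma 1, at least $cN\rho$ of the points in (9) lie in $Q(x_*,\rho)$. They are $cN^{-\tau}$-separated. So one of them, say $y$, has only $O(1)$ zeros within distance $N^{-\tau-1}$. For this point,
$$-\gamma n/4\ge-CN\rho\log N+C\log\min_i|y-\zeta_i| .$$
Since $N\rho\log N=o(n)$, the point $y$ is within $e^{-cn}$ of some $\zeta_i$. The zeros do not depend on $x$, so $|\mathcal B_n|\le CN^2e^{-cn}$. This proves (iii). ∎

**Proof of the Corollary.** Let $\mathcal N$ be the integrated density of states and $L(E)$ the Lyapunov exponent of the Schrödinger cocycle. The Thouless formula $L(E)=\int\log|E-E'|\,d\mathcal N(E')$ holds for complex $E$. For real $E$ it gives
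$$L(E+ih)-L(E)=\frac12\int\log\Big(1+\frac{h^2}{(E-E')^2}\Big)d\mathcal N(E')\ge\frac{\log2}{2}\big(\mathcal N(E+h)-\mathcal N(E-h)\big).$$
Theorem 1(ii) covers complex cocycles, so it bounds the left side. Compactness makes the bound uniform on the interval. ∎

## 8. Proof of Theorem 3

We make $g$ vanish on an ellipsoid that passes extremely close to many points of one orbit. As in [L+], these points come from a progression generated by short orbit vectors. A small perturbation then exchanges the two invariant directions. This mechanism is familiar from random cocycles [DKS].

Let $\mathcal W=\{W\in\mathrm{GL}_d(\mathbb R):\|W\|<1/2\}$. For $W\in\mathcal W$ put
$$q_W(z)=\sum_{s=1}^d(W^{-1}z)_s^2,\qquad f_W(z)=\prod_{\ell\in\mathbb Z^d}\big(1-e^{1-q_W(z-\ell)}\big).$$
The product converges locally uniformly in $(W,z)$. The function $f_W$ is entire, periodic and real on $\mathbb R^d$. Its real zero set is $W\mathbb S^{d-1}+\mathbb Z^d$.

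Let $R_i\to\infty$ be integers, to be chosen in Step 4, such that
$$\nu_i:=\#\{u\in\mathbb Z^d:\|u\|^2=R_i\}\to\infty .$$
Put $N_i=\lceil R_i^{(\tau+1)/2}\log R_i\rceil$.

**Step 1: choice of the ellipsoid.** Let $\mathcal O_i$ be the set of $W\in\mathcal W$ such that $|f_W(j\omega)|<e^{-N_i}$ for at least $\nu_i$ integers $j$ with $|j|\le N_i$. This set is open. We claim that every nonempty open subset of $\mathcal W$ meets $\mathcal O_i$ for all large $i$.

Fix $W_0\in\mathcal W$ and a small $\eta>0$, and write $M=\sqrt{R_i}$. By Lemma 1, for $1\le s\le d$ there are integers $0\le j_s\le C(M/\eta)^\tau$ and vectors $y_s\in j_s\omega+\mathbb Z^d$ such that $My_s$ is within $\eta$ of the $s$-th column of $W_0$. Let $W$ have columns $My_s$.

If $u\in\mathbb Z^d$ and $\|u\|=M$, then $j=\sum_su_sj_s$ satisfies $j\omega\equiv Wu/M \pmod{\mathbb Z^d}$. So $f_W(j\omega)=0$. Moreover $|j|\le C\eta^{-\tau}M^{\tau+1}\le N_i$ for large $i$. Different $u$ give different $j$, because $W\mathbb S^{d-1}$ has diameter less than $1$. This proves the claim.

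By Baire's theorem, the matrices $W$ lying in infinitely many $\mathcal O_i$ form a residual set. Fix such a $W$ and put $g=\lambda f_W^2$, with $\lambda>0$ chosen so that $\int\log g=1$. Then $L_1(A^0)=1$ and $L_2(A^0)=0$.

**Step 2: a large exceptional set.** Let $i$ be large with $W\in\mathcal O_i$. Put $n=2N_i+1$, $\nu=\nu_i\le n$ and
$$g_n(x)=\prod_{0\le j<n}g(x+j\omega).$$
Let $\rho=e^{-C_1n/\nu}$, where $C_1$ is a large constant. Since $\nu_i\to\infty$, we have $\rho\ge e^{-N_i}$ for large $i$.

If $x\in Q(-N_i\omega,\rho)$, then $\nu$ of the factors of $g_n(x)$ are at most $C\rho^2$, and the others are at most $C$. Here $C$ depends only on $g$. For large $C_1$ this gives $g_n(x)\le C^n\rho^{2\nu}\le e^{-2n}$. Hence
$$|\{g_n\le e^{-2n}\}|\ge e^{-dC_1n/\nu}.\tag{10}$$
On this set, $\|A^0_n\|=\max(g_n,1)=1$.

**Step 3: the perturbation.** All entries of $A^h$ are nonnegative. In the expansion of the $(1,1)$ entry of $A_n^h$, keep only the index paths $1\to1\to\dots\to1$ and $1\to2\to\dots\to2\to1$. This gives
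$$(A^h_n)_{11}\ge g_n+h^2.$$
The $(1,1)$ entry is supermultiplicative on nonnegative matrices. Therefore
$$L_1(A^h)\ge\frac1n\int\log(g_n+h^2)=1+\frac1n\int\log\Big(1+\frac{h^2}{g_n}\Big).$$
For $h=e^{-n}$, (10) yields
$$L_1(A^h)-L_1(A^0)\ge\frac{\log2}{n}\,e^{-dC_1n/\nu}.\tag{11}$$

**Step 4: choice of the radii.** For any $d\ge2$, let $R_i$ be the product of the first $i$ primes congruent to $1$ modulo $4$. The formula for the number of representations as a sum of two squares gives $\nu_i\ge2^i$. The prime number theorem in progressions gives $\log R_i=O(i\log i)$. Hence $\nu\ge n^{c/\log\log n}$. After decreasing $c$, (10) and (11) give the first assertion of the theorem.

Now let $d\ge3$. There are at least $cX^{d/2}$ lattice points with $X\le\|u\|^2\le2X$. By pigeonholing we can choose $R_i\to\infty$ with $\nu_i\ge cR_i^{(d-2)/2}$. Then
$$n/\nu\le n^{1-\frac{d-2}{\tau+1}+o(1)}.$$
If $\omega$ is typical, intersect the residual sets obtained for $\tau=d+1/s$, $s=1,2,\dots$. For $W$ in the intersection, a diagonal sequence of scales satisfies $n/\nu\le n^{3/(d+1)+o(1)}$. Now (10) and (11) give the second assertion. ∎

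## References

[BN] G. Binyamini, D. Novikov, *Complex cellular structures*, Ann. of Math. 190 (2019), 145–248.

[BP] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989).

[BGS] J. Bourgain, M. Goldstein, W. Schlag, *Anderson localization for Schrödinger operators on $\mathbb Z^2$ with quasi-periodic potential*, Acta Math. 188 (2002).

[DK1] P. Duarte, S. Klein, *Large deviations for quasi-periodic cocycles with singularities*, arXiv:1410.0909.

[DK2] P. Duarte, S. Klein, *Lyapunov Exponents of Linear Cocycles: Continuity via Large Deviations*, Atlantis Press, 2016.

[DK3] P. Duarte, S. Klein, *Continuity, positivity and simplicity of the Lyapunov exponents for quasi-periodic cocycles*, J. Eur. Math. Soc. 21 (2019); arXiv:1603.06851.

[DKS] P. Duarte, S. Klein, M. Santos, *A random cocycle with non Hölder Lyapunov exponent*, Discrete Contin. Dyn. Syst. 39 (2019).

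[GS] M. Goldstein, W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001), 155–203.

[H] P. Habegger, *Diophantine approximations on definable sets*, Selecta Math. 24 (2018).

[Le] B. Ya. Levin, *Lectures on Entire Functions*, American Mathematical Society, 1996.

[Li] W. Liu, *Quantitative inductive estimates for Green's functions of non-self-adjoint matrices*, Anal. PDE 15 (2022); arXiv:2007.00578.

[L+] W. Liu, M. Powell, Y. M. Tang, X. Wang, R. Zhang, J. Zhou, *Semi-algebraic discrepancy estimates for multi-frequency shift sequences with applications to quantum dynamics*, arXiv:2507.19783.

[P] M. Powell, *Pointwise modulus of continuity of the Lyapunov exponent and integrated density of states for analytic multi-frequency quasiperiodic $M(2,\mathbb C)$ cocycles*, arXiv:2310.10472.

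[PW] J. Pila, A. J. Wilkie, *The rational points of a definable set*, Duke Math. J. 133 (2006).

[T] K. Tao, *Hölder continuity of Lyapunov exponent for quasi-periodic Jacobi operators*, Bull. Soc. Math. France 142 (2014), 635–671.
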